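\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cond}[thm]{Condition}
\newtheorem{expl}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fl}{\mathfrak l}
\newcommand{\bn}{\mathbf n}
\newcommand{\bx}{\mathbf x}
\newcommand{\bPi}{\boldsymbol\Pi}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\sT}{\mathscr T}
\newcommand{\eps}{\varepsilon}
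\newcommand{\dif}{\,\mathrm d}

\title{\textsc{Locality of models in regularity structures}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The solution of a singular stochastic PDE is a function of a model above the noise. There are infinitely many such models, and the one used in practice is obtained by mollifying and renormalising. We prove that it is singled out, up to the usual constants, by \emph{locality}: when the interaction is switched on only inside an open set, the model should depend only on the noise in that set.

We classify the local models of subcritical semilinear equations, assuming no integrability, differentiability or approximability of the model. Suppose that the noise decorrelates with exponent $\theta$, which for white noise is half the scaling dimension, and that all products have degree above $-\theta$. Then the local models are parametrised by one deterministic H\"older distribution for each product of negative degree. The stationary ones are exactly the limits of renormalised canonical models, and the centred one is the BPHZ model.

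For fractional Gaussian noises we show that variance blow-up is an obstruction to every local construction. For example, the KPZ equation with a noise that is white in time and has Hurst index $H\le 1/2$ in space admits a local model if and only if $H>1/4$.
\end{abstract}

\tableofcontents

\section{Introduction}

The Picard iterates of an equation $u=K*F(u,\xi)$ on $\R^d$ are built from expressions
\begin{equation}\label{eq:formal}
\int \phi(\bx)\prod_{e}K(x_{e_-}-x_{e_+})\prod_{v}\xi(x_v)\dif\bx ,
\end{equation}
where $\bx=(x_v)_{v\in V}$ is indexed by the vertices of a tree, $e$ runs over its edges, and $v$ runs over the vertices that carry a noise. When $\xi$ is rough these expressions are ill-defined. In Hairer's theory of regularity structures \cite{Hai14} they are supplied by a \emph{model}, and the solution is a continuous function of the model.

Like rough paths, models are far from unique \cite{LV07,TZ20,BH18}. One normally uses the BPHZ model, obtained by mollifying the noise, subtracting the counterterms of \cite{BHZ19}, and passing to the limit \cite{CH16,HS24}. This leaves two questions. Which property of the limit distinguishes it, and its finite renormalisations, from all other models? And when the limit fails to exist because a variance diverges \cite{Hai25,GT24,GH26}, could another construction succeed?

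For rough paths, Chevyrev and Ferrucci \cite{CF26} proposed locality as the distinguishing property: the lift on an interval should be a function of the increments on that interval. They proved that the square-integrable local lifts of fractional Brownian motion are deterministic translations of the canonical one if $H>1/4$, and that none exist if $H\le1/4$ and there are at least two components. Han \cite{Han26} then proved their conjecture that square-integrability is unnecessary.

This definition does not transfer directly to models, since already $K*\xi$ depends on the noise far away. However, if $\phi$ is supported in $U^V$, then \eqref{eq:formal} involves only the noise in $U$. Such test functions arise when $F$ is multiplied by a cut-off supported in $U$. We call a model \emph{local} if it retains this property, and we show that this notion answers both questions.

\paragraph{Deterministic results.}
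To define locality we need to evaluate \eqref{eq:formal} for all test functions $\phi$. Theorem~\ref{thm:dictionary} shows that an admissible model is equivalent to a family of distributions $T_\tau$ on $(\R^d)^V$, one for each tree $\tau$, which obey a scaling bound and a Chen identity. We call such a family a \emph{lift}. The Chen identity determines $T_\tau$ from smaller trees away from the diagonal of $(\R^d)^V$, so all the freedom in a model sits on this diagonal.

\paragraph{Stochastic results.}
Our main result, Theorem~\ref{thm:main}, classifies the local random models. The noise need not be Gaussian or stationary. We assume that it has moments and that its local functionals decorrelate with some exponent $\theta$. For white noise $\theta=D/2$, where $D$ is the scaling dimension. If all products have degree above $-\theta$, then the local models are in bijection with families of \emph{deterministic} H\"older distributions indexed by the products of negative degree. In particular they automatically have all moments. The theorem covers, for instance, the white-noise driven KPZ, generalised KPZ and $\Phi^4_3$ equations, and the parabolic Anderson and stochastic Yang--Mills equations in dimensions two and three.

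For stationary models the parameters are constants, and Corollary~\ref{cor:renorm} shows that the stationary local models are exactly the limits of the renormalised models of \cite{BHZ19}. Thus the freedom in choosing counterterms is precisely the freedom left by locality. By \cite{BCCH21}, the solutions built on these models are the limits of solutions to the renormalised equations. For white noise one need not even assume that the model is a function of the noise: independence between disjoint regions is enough (Corollary~\ref{cor:indep}).

Theorem~\ref{thm:nonexist} answers the second question for fractional Gaussian noises. If a non-degenerate first-order product has degree at most $-D/2$, then there is no local model at all, although the equation may still be subcritical.

\paragraph{Related work.}
Convergence of the BPHZ model is known under cumulant bounds \cite{CH16} and under a spectral gap inequality \cite{LOTT24,HS24,BH23}. We use neither, and construct the models directly from locality. The closest uniqueness result for models is due to Tempelmayr \cite{Tem23}, who characterises the centred model of a quasilinear equation, under a spectral gap assumption, by conditions involving its Malliavin derivative. In \cite{BB26} the word locality refers to a different property, that of the counterterms.

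The inductive extension of distributions to the diagonal is the method of Epstein and Glaser \cite{EG73}, applied to formal expansions of stochastic PDEs in \cite{DDRZ22}. Kernels with several variables also underlie the flow approach \cite{Duc21}. In perturbative quantum field theory, the principle that locality and further axioms leave only finite renormalisations is well established, see \cite{HW01}. The gain of $D/2$ from independence is familiar from stochastic sewing and reconstruction \cite{Le20,Ker21}. Lemma~\ref{lem:zeroone} is a multi-dimensional relative of the rigidity statement in \cite{Han26}, and the proof of Theorem~\ref{thm:nonexist} adapts Han's resampling scheme for the L\'evy area.

\paragraph{Notation.}
Fix a scaling $\fs\in\{1,2,\dots\}^d$ and set $D=\sum_i\fs_i$. We write $\lambda\cdot x=(\lambda^{\fs_i}x_i)_i$ and $|x|=\max_i|x_i|^{1/\fs_i}$, and $B(x,\lambda)$ is the open ball of this metric. The degree of a multi-index is $|k|=\sum_i\fs_ik_i$. The $L^p(\P)$ norm is denoted by $\|\cdot\|_p$.

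For a finite set $V$, a \emph{$\lambda$-bump at $x$} is a smooth function $\phi$ supported in $B(x,\lambda)^V$ with $|\partial^{\mathbf k}\phi|\le\lambda^{-|\mathbf k|}$ for $|\mathbf k|\le r$. The order $r$ is a large integer, which may increase by a fixed amount at each step of an induction. We use the same word when these conditions hold up to fixed constants. All estimates are uniform over $|x|,\lambda\le R$, with constants depending on $R$.

We let $\cC^\gamma_V$ be the space of distributions $A$ on $(\R^d)^V$ such that $|A(\phi)|\lesssim\lambda^{\gamma+D}$ for all $\lambda$-bumps. The best constants are its seminorms. If $V$ is a point we write $\cC^\gamma$. This is the local H\"older--Besov space for $\gamma<0$, and it is $\{0\}$ for $\gamma>0$. We use two standard facts.
\begin{itemize}
\item[(F1)] For each $\mu>0$ there is a partition of unity on $\R^d$ by $\mu$-bumps $\zeta_y$ at the points $y\in\mu\cdot\Z^d$.
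\item[(F2)] For each $x,\lambda$ there are $\lambda$-bumps $\phi_n$, each a tensor product of functions of one vertex variable, such that every $\lambda$-bump at $x$ of sufficiently higher order equals $\sum_nc_n\phi_n$ with $|c_n|\lesssim n^{-2}$. (Expand in a Fourier series on a larger box and multiply by a cut-off.)
\end{itemize}

\section{Lifts and models}\label{sec:determ}

Fix finitely many kernels $K_a$, compactly supported in $B(0,1)$ and smooth away from $0$, with
\[
|\partial^kK_a(x)|\lesssim_k|x|^{\beta_a-D-|k|},\qquad \beta_a>0 .
\]
Derivatives of a kernel count as separate kernels, so $\beta_a>0$ expresses that the equation is semilinear. A noise is a tuple $\xi=(\xi_1,\dots,\xi_m)$ with $\xi_i\in\cC^{\alpha_i}$ and $\alpha_i<0$. We put $\xi_0=1$ and $\alpha_0=0$.

A \emph{tree} $\tau$ has a vertex set $V$, a root $\rho$ and an edge set $E$. Each vertex has a label $\fl(v)\in\{0,\dots,m\}$. Each edge $e=(e_-,e_+)$, with $e_-$ nearer to the root, carries one of the kernels, written $K_e$. The degree of $\tau$ is
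\[
|\tau|=\sum_{v\in V}\alpha_{\fl(v)}+\sum_{e\in E}\beta_e .
\]
Removing $e$ leaves two trees $\tau_e^-\ni e_-$ and $\tau_e^+\ni e_+$. We set $z_e=x_{e_-}-x_{e_+}$ and regard $K_e$ as the function $K_e(z_e)$ of $\bx$. A tree is \emph{planted} if its root has label $0$ and exactly one edge. It is \emph{composite} if it has an edge and is not planted. Composite trees are the products referred to in the introduction.

We fix a finite set $\sT$ of trees which contains all connected subgraphs of its elements. The trees needed to solve a subcritical equation form such a set. We assume that $|\tau|$ and $|\tau_e^+|+\beta_e$ are not integers whenever $e$ is an edge of $\tau\in\sT$. This can be arranged by lowering the $\beta_a$ slightly.

\begin{defn}[Lift]\label{def:lift}
A \emph{lift} of $\xi$ is a family $T_\tau\in\cC_V^{|\tau|}$, $\tau\in\sT$, invariant under isomorphisms of trees, with the following properties.
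\begin{itemize}
\item[(L1)] If $\tau$ is a single vertex with label $i$, then $T_\tau=\xi_i$.
\item[(L2)] For each edge $e$, the \emph{Chen identity} $T_\tau=K_e\,(T_{\tau_e^-}\otimes T_{\tau_e^+})$ holds on the open set $\{z_e\ne0\}$.
\item[(L3)] If $\tau$ is planted with root edge $e$, then $T_\tau(\phi)=T_{\tau_e^+}(\tilde\phi)$, where $\tilde\phi=\int K_e(z)\,\phi|_{x_\rho=x_{e_+}+z}\dif z$.
\end{itemize}
\end{defn}

By (L2), $T_\tau$ vanishes unless all $|z_e|<1$. It can therefore be applied to smooth functions that are compactly supported in $x_\rho$ only. In (L3), if $\phi$ is a $\lambda$-bump then $\tilde\phi$ is $\lambda^{\beta_e}$ times a $\lambda$-bump. Hence, given a lift on smaller trees, (L3) defines an element of $\cC_V^{|\tau|}$, and this element satisfies (L2). Only composite trees involve a choice.

\begin{expl}\label{ex:rp}
Let $d=1$ and $\xi=\dot X$, and let $K$ agree with the Heaviside function near $0$. A rough path above $X$ gives a lift on linear trees. For $\phi$ supported in a short interval, $T_\tau(\phi)$ is the rough integral $\int_{u_1<\dots<u_n}\phi\dif X^{i_1}_{u_1}\cdots\dif X^{i_n}_{u_n}$, and (L2) comes from the usual Chen identity.
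\end{expl}

Let $\chi$ be smooth, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Set
\[
\chi_j(z)=\chi(2^j\cdot z),\qquad \Theta_j=\prod_{e\in E}\chi_j(z_e),\qquad
\mathcal A_j=\Big\{2^{-j-1}\le\max_e|z_e|\le2^{1-j}\Big\}.
\]
The \emph{diagonal} is the set where all the $x_v$ coincide.

\begin{lem}\label{lem:offdiag}
Let $\tau$ be composite, and suppose a lift is given on the trees with fewer edges. The right-hand sides of (L2) define a distribution $T_\tau^\circ$ off the diagonal. It equals $\sum_{j\ge0}S_j$ there, where $S_j=(\Theta_j-\Theta_{j+1})T^\circ_\tau$ is supported in $\mathcal A_j$ and satisfies $|S_j(\phi)|\lesssim2^{-j(|\tau|+D)}$ for $2^{-j}$-bumps.
\end{lem}

\begin{proof}
The sets $\{z_e\neq0\}$ cover the complement of the diagonal. On $\{z_e\ne0,\ z_f\ne0\}$, both prescriptions equal $K_eK_f$ times the tensor product of the three remaining pieces. So they glue, and $\Theta_0=1$ near the support of the result.

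Order the edges and telescope to write $\Theta_j-\Theta_{j+1}=\sum_e\Theta_{j,e}$, where
$\Theta_{j,e}=(\chi_j-\chi_{j+1})(z_e)\prod_{f<e}\chi_{j+1}(z_f)\prod_{f>e}\chi_j(z_f)$. Then
\begin{equation}\label{eq:Sj}
S_j(\phi)=\sum_{e}(T_{\tau_e^-}\otimes T_{\tau_e^+})(K_e\Theta_{j,e}\phi).
\end{equation}
If $\phi$ is a $2^{-j}$-bump, then $K_e\Theta_{j,e}\phi$ is $2^{-j(\beta_e-D)}$ times such a bump. The bound follows from (F2) and $|\tau|=|\tau_e^-|+|\tau_e^+|+\beta_e$.
\end{proof}

For $\bn\in(\N^d)^{V\setminus\{\rho\}}$ define
\[
Q_\bn(\bx)=\prod_{v\ne\rho}(x_v-x_\rho)^{n_v},\qquad \phi_\bn(y)=(\partial^\bn\phi)(y,\dots,y),\qquad N_\tau=\{\bn:|\tau|+|\bn|<0\}.
\]
In products such as $\psi Q_\bn$, a function $\psi$ on $\R^d$ is evaluated at $x_\rho$. For distributions $b=(b_\bn)_{\bn\in N_\tau}$ on $\R^d$, let
\[
\cD_b(\phi)=\sum_{\bn\in N_\tau}\frac1{\bn!}\,b_\bn(\phi_\bn).
\]

\begin{lem}\label{lem:diag}
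The elements of $\cC_V^{|\tau|}$ supported on the diagonal are exactly the $\cD_b$ with $b_\bn\in\cC^{|\tau|+|\bn|}$. Moreover, $b_\bn(\psi)=\cD_b(\psi Q_\bn\Theta_j)$ for every $j$.
\end{lem}

\begin{proof}
A distribution $A$ supported on the diagonal is a locally finite sum $\sum_\bn b_\bn(\phi_\bn)/\bn!$ with $b_\bn(\psi)=A(\psi Q_\bn\Theta_j)$, see \cite[Theorem 2.3.5]{Hor}. Let $\psi$ be a $\lambda$-bump and $2^{-j}\asymp\lambda$. Then $\psi Q_\bn\Theta_j$ is $\lambda^{|\bn|}$ times a $\lambda$-bump. Thus $A\in\cC_V^{|\tau|}$ implies $b_\bn\in\cC^{|\tau|+|\bn|}$, and so $b_\bn=0$ for $\bn\notin N_\tau$. The converse holds because $\lambda^{|\bn|}\phi_\bn$ is a $\lambda$-bump whenever $\phi$ is.
\end{proof}

Let $N$ be the least non-negative integer with $|\tau|+N>0$, so that $N_\tau=\{|\bn|<N\}$. Fix a compactly supported mollifier $\varrho$ whose moments of degrees $1,\dots,N$ vanish, and let $\varrho_j$ be its rescaling to scale $2^{-j}$. For a distribution $A$ supported in $\{\max_e|z_e|\le 2^{1-j}\}$, define
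\[
(\cE_jA)(\phi)=A\Big(\phi-\sum_{\bn\in N_\tau}\frac1{\bn!}(\varrho_j*\phi_\bn)\,Q_\bn\Big).
\]

\begin{lem}\label{lem:extension}
Let $A_j$ be supported in $\mathcal A_j$, with $|A_j(\phi)|\lesssim2^{-j(|\tau|+D)}$ for $2^{-j}$-bumps. Then $\sum_{j\geq 0}\cE_jA_j$ converges to an element of $\cC_V^{|\tau|}$ which equals $\sum_jA_j$ off the diagonal.
\end{lem}

\begin{proof}
Let $\phi$ be a $\lambda$-bump and $\mu=2^{-j}$. Suppose first that $\mu<4\lambda$. By Taylor's formula and the vanishing moments of $\varrho$, the argument of $A_j$ has $\mathbf k$-th derivatives $O((\mu/\lambda)^N\mu^{-|\mathbf k|})$ in the region $\max_e|z_e|\lesssim\mu$. Using (F1) in the variable $x_\rho$, we split it into $O((\lambda/\mu)^D)$ pieces and obtain
\begin{equation}\label{eq:ext1}
|(\cE_jA_j)(\phi)|\lesssim(\lambda/\mu)^{D-N}\mu^{|\tau|+D}=\lambda^{|\tau|+D}(\mu/\lambda)^{|\tau|+N}.
\end{equation}
This step uses only that $\max_e|z_e|\le2\mu$ on the support of $A_j$.

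If $\mu\ge4\lambda$, then $A_j(\phi)=0$, and $\varrho_j*\phi_\bn$ is $\lambda^{-|\bn|}(\lambda/\mu)^D$ times a $\mu$-bump. Hence
\begin{equation}\label{eq:ext2}
|(\cE_jA_j)(\phi)|\lesssim\lambda^{|\tau|+D}\sum_{\bn\in N_\tau}(\mu/\lambda)^{|\tau|+|\bn|}.
\end{equation}
Both bounds sum over $j$ to $O(\lambda^{|\tau|+D})$. Finally, all $\phi_\bn$ vanish if $\phi$ vanishes near the diagonal.
\end{proof}

We now recall admissible models for the reduced structures of \cite{BHZ19}. The model space is spanned by the decorated trees $\tau^\bn$, with $\tau\in\sT$, $\bn\in(\N^d)^V$ and degree $|\tau|+|\bn|$. Each can be written as $X^k\Xi_i\prod_l\cI_{a_l}(\sigma_l)$, where $\Xi_0=1$.

\begin{defn}[Model]
Let $\bPi$ be a linear map from the model space to distributions on $\R^d$ with
\[
\bPi\Xi_i=\xi_i,\qquad\bPi(X^k\sigma)=x^k\,\bPi\sigma,\qquad\bPi\cI_a\sigma=K_a*\bPi\sigma .
\]
Set $\Pi_x=\bPi F_x$, where $F_x$ is multiplicative, $F_xX=X-x$, $F_x\Xi_i=\Xi_i$, and
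\[
F_x\cI_a\sigma=\cI_aF_x\sigma-\sum_{|k|<|\sigma|+\beta_a}\frac{(X-x)^k}{k!}\sum_{j\ge0}(\partial^kK_{a,j}*\Pi_x\sigma)(x),\qquad K_{a,j}=(\chi_j-\chi_{j+1})K_a .
\]
We call $\bPi$ a \emph{model} above $\xi$ if $|(\Pi_x\sigma)(\varphi)|\lesssim\lambda^{|\sigma|+D}$ for every decorated tree $\sigma$ and every $\lambda$-bump $\varphi$ at $x$.
\end{defn}

The sums over $j$ converge by the bound on $\Pi_x\sigma$. As usual, the bounds on $\Gamma_{xy}=F_x^{-1}F_y$ follow from multiplicativity and the argument of \cite[Theorem 5.14]{Hai14}, so we do not list them.

\begin{thm}\label{thm:dictionary}
The formula $(\bPi\tau^\bn)(\varphi)=T_\tau(\varphi\,\bx^\bn)$ defines a bijection between the lifts of $\xi$ and the models above $\xi$. It is continuous in both directions.
\end{thm}

\begin{proof}
\emph{From lifts to models.} The three identities for $\bPi$ follow from (L1) and (L3). We prove the bound on $\Pi_x\tau^\bn$ by induction on the number of edges. Let $\varphi$ be a $\lambda$-bump at $x$. For a vertex $v$ at height $h$, choose a $\lambda$-bump $\eta_v$ equal to $1$ on $B(x,(2h+1)\lambda)$ and supported in $B(x,(2h+2)\lambda)$. Note that $\varphi=\varphi\eta_\rho$.

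Allow vertices to be decorated by smooth functions, and evaluate a decorated tree by applying $T$ to the product of its decorations. For an edge $e$, let $\sigma_e$ be the decorated branch above it, and let $P_e$ be the polynomial subtracted in the definition of $F_x\cI_e\sigma_e$. Then
\[
F_x\cI_e\sigma_e=\cI_e(\eta_{e_+}F_x\sigma_e)+\cI_e((1-\eta_{e_+})F_x\sigma_e)-P_e .
\]
The supports of $\eta_{e_-}$ and $1-\eta_{e_+}$ are at distance at least $\lambda$. So if $e_-$ carries the factor $\eta_{e_-}$, then (L2) allows us to replace the last two terms by the function
\[
H_e=K_e*\big((1-\eta_{e_+})\Pi_x\sigma_e\big)-P_e .
\]
Starting at the root and iterating in the first term, we get
\begin{equation}\label{eq:cutoff}
(\Pi_x\tau^\bn)(\varphi)=\sum_{\sigma}T_\sigma\Big(\varphi\prod_{v\in\sigma}\eta_v(x_v)(x_v-x)^{n_v}\prod_{e\in\partial\sigma}H_e(x_{e_-})\Big).
\end{equation}
Here $\sigma$ runs over the subtrees containing the root, and $\partial\sigma$ is the set of edges leaving $\sigma$.

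It now suffices to show that $|\partial^kH_e|\lesssim\lambda^{\gamma-|k|}$ on the support of $\eta_{e_-}$, where $\gamma=|\sigma_e|+\beta_e\notin\Z$. Write $f=\Pi_x\sigma_e$ and $\eta=\eta_{e_+}$. Let $P_j$ be the Taylor polynomial of $K_{e,j}*f$ at $x$ with degrees below $\gamma$, so that $H_e=\sum_j\big(K_{e,j}*((1-\eta)f)-P_j\big)$. By induction, $|\partial^l(K_{e,j}*f)|\lesssim2^{-j(\gamma-|l|)}$ within distance $O(2^{-j})$ of $x$.

If $2^{1-j}<\lambda$, the $j$-th term is $-P_j$. Its $k$-th derivative is bounded by a multiple of $\sum_{|l|<\gamma}\lambda^{|l|-|k|}2^{-j(\gamma-|l|)}$, which sums as required. If $2^{1-j}\ge\lambda$, write the $j$-th term as $(K_{e,j}*f-P_j)-K_{e,j}*(\eta f)$. By Taylor's formula, the $k$-th derivative of the bracket is $O(\lambda^{\gamma-|k|}(2^j\lambda)^{M-\gamma})$, where $M$ is the least non-negative integer above $\gamma$. This also sums as required. Since $K_{e,j}$ is supported in an annulus, the remaining part is non-zero only when $2^{-j}\asymp\lambda$, and then its $k$-th derivative is $O(\lambda^{\gamma-|k|})$.

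\emph{From models to lifts.} Let $\bPi$ be a model, and suppose that it comes from a unique lift on the trees with fewer edges than $\tau$. Single vertices and planted trees are settled by (L1) and (L3), so let $\tau$ be composite. By Lemmas~\ref{lem:offdiag} and~\ref{lem:extension}, $T'_\tau=\sum_j\cE_jS_j$ extends the lift to $\tau$. Let $\bPi'$ be the corresponding model.

For a polynomial $p$ in $\bx$, let $\tau[p]$ be the corresponding linear combination of the $\tau^\bn$. Then $F_x\tau[p]$ is the sum of $\tau[p(\cdot-x)]$ and terms with fewer edges, and these terms are the same for both models. As $Q_\bn$ is translation invariant,
\[
b_\bn:=(\bPi-\bPi')\tau[Q_\bn]=(\Pi_x-\Pi'_x)\tau[Q_\bn]\qquad\text{for every }x .
\]
Hence $b_\bn\in\cC^{|\tau|+|\bn|}$, and $b_\bn=0$ for $\bn\notin N_\tau$. The polynomials $x_\rho^kQ_\bn$ span all polynomials, so $T_\tau=T'_\tau+\cD_b$ reproduces $\bPi$ on every decoration of $\tau$. By Lemma~\ref{lem:diag} it is the only such choice.

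Every step is multilinear in quantities already controlled, so the same estimates applied to differences give continuity.
\end{proof}

From now on we identify models with lifts. Let $\sT_-$ be the finite set of isomorphism classes of pairs $(\tau,\bn)$ with $\tau\in\sT$ composite and $\bn\in N_\tau$. These are the unplanted decorated trees of negative degree with at least one edge and no polynomial at the root. The lemmas above show that every $\xi$ has models, and that one chooses an arbitrary element of $\cC^{|\tau|+|\bn|}$ for each $(\tau,\bn)\in\sT_-$, as in \cite{BH18}. For a random noise, these choices may be arbitrary random variables. We now show that locality removes all of this randomness.

\section{Local models above a random noise}\label{sec:stoch}

Let $(\cF_U)$ be an increasing family of complete $\sigma$-algebras indexed by the open sets $U\subset\R^d$. The main example is the \emph{natural} family, in which $\cF_U$ is generated by $\xi|_U$.

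\begin{defn}[Locality]
A random distribution $A$ on $(\R^d)^V$ is \emph{local} if $A(\phi)$ is $\cF_U$-measurable whenever $\phi$ is supported in $U^V$. A random model is \emph{local} if each $T_\tau$ is local.
\end{defn}

In Example~\ref{ex:rp}, a rough path that is local in the sense of \cite{CF26} gives a local lift. We impose no integrability on models. On the noise we assume the following.

\begin{cond}\label{cond:noise}
The noise $\xi$ is local, and there are $\theta>0$ and $0<\kappa\le\min_{i\geq 1}|\alpha_i|$ such that for every $p<\infty$:
\begin{itemize}
\item[(M)] $\|\xi_i(\phi)\|_p\lesssim\lambda^{\alpha_i+\kappa+D}$ for all $\lambda$-bumps $\phi$ and all $i\geq 1$.
\item[(D)] For each $C\ge1$ there is $q<\infty$ with the following property. If $\mu\le\lambda$, and $Y_y$ is $\cF_{B(y,C\mu)}$-measurable for each $y\in(\mu\cdot\Z^d)\cap B(x,\lambda)$, then
\[
\Big\|\sum_y(Y_y-\E Y_y)\Big\|_p\lesssim(\lambda/\mu)^{D-\theta}\max_y\|Y_y\|_q .
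\]
\end{itemize}
\end{cond}

Our Gaussian example is \emph{fractional noise} with indices $H_1,\dots,H_d\in(0,1)$. Its components are independent, centred and stationary, with spectral density
\[
w(\omega)=\prod_{i=1}^d|\omega_i|^{1-2H_i}.
\]
Its scaling exponent is $\bar\alpha=\sum_i\fs_i(H_i-1)$. White noise is the case where all $H_i=1/2$, and for $d=1$ we get the derivative of fractional Brownian motion.

\begin{lem}\label{lem:examples}
\begin{itemize}
\item[(a)] If $\cF_U$ and $\cF_{U'}$ are independent whenever $U$ and $U'$ are at positive distance, then (D) holds with $\theta=D/2$.
\item[(b)] Fractional noise with its natural family satisfies Condition~\ref{cond:noise} for any $\alpha_i<\bar\alpha$, with $\theta=\sum_i\fs_i\min(1/2,1-H_i)$.
\end{itemize}
\end{lem}

\begin{proof}
For (a), split the grid into boundedly many classes in which the balls are separated. Within a class the $Y_y$ are independent, and the Marcinkiewicz--Zygmund inequality applies.

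For (b), (M) follows by scaling. In (D) we may take $\mu=1$ and $\lambda=L\ge1$, again by scaling. Let $\cH$ be the Hilbert space of the noise, and let $\cH_y$ be the closure of the test functions supported in $B(y,C)$.

Suppose first that $d=1$ and that $|y-y'|$ is large. Test functions $f\in\cH_y$ and $g\in\cH_{y'}$ have inner product $c_H\iint f(s)g(t)|s-t|^{2H-2}\dif s\dif t$, with $c_{1/2}=0$. Cut off the kernel and expand it by (F2). For a $1$-bump $\psi$ we have $|\int f\psi|^2\lesssim\|f\|^2_\cH\int|\hat\psi|^2/w\lesssim\|f\|^2_\cH$. Hence
\[
|\langle f,g\rangle|\lesssim |c_H|\,|y-y'|^{2H-2}\|f\|_\cH\|g\|_\cH ,
\]
as in \cite[\S3.1]{CF26}. For general $d$, the spaces $\cH_y$ are tensor products and the one-dimensional correlation bounds multiply. Schur's test then gives, for $h_y\in\cH_y$,
\begin{equation}\label{eq:schur}
\Big\|\sum_yh_y\Big\|_\cH^2\lesssim\prod_iL^{\fs_i(2H_i-1)_+}\sum_y\|h_y\|_\cH^2=L^{D-2\theta}\sum_y\|h_y\|^2_\cH .
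\end{equation}
Let $\nabla$ be the Malliavin derivative and $\mathcal N$ the number operator. Meyer's inequality \cite[\S1.5]{Nua06} states that $\|Y\|_p\asymp\|\nabla\mathcal N^{-1/2}Y\|_{L^p(\P;\cH)}$ for centred $Y$ and $1<p<\infty$. The variable $\nabla\mathcal N^{-1/2}(Y_y-\E Y_y)$ takes values in $\cH_y$. For $p\ge2$, \eqref{eq:schur} and Minkowski's inequality therefore give (D) with $q=p$.
\end{proof}

The proof of (a) also gives $\theta=D/2$ for spatially periodic white noise. It gives half the spatial dimension for time-independent white noise.

\begin{lem}[Kolmogorov criterion]\label{lem:kolmogorov}
Let $A$ be a random distribution with $\|A(\phi)\|_p\le M\lambda^{\gamma+\delta+D}$ for all $\lambda$-bumps, where $\delta>0$ and $p>\max(1,D/\delta)$. Then its $\cC_V^\gamma$ seminorms are $O(M)$ in $L^p$. If $A^\eps$ satisfy this bound uniformly and $A^\eps(\phi)\to0$ in $L^p$ for each $\phi$, then their seminorms tend to $0$ in $L^p$.
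\end{lem}

\begin{proof}
By (F2), a seminorm is bounded by a multiple of $\sum_{k}2^{k(\gamma+D)}\sum_nn^{-2}\max_y|A(\phi_n^{k,y})|$. Here $y$ runs over $O(2^{kD})$ grid points, and the $\phi_n^{k,y}$ are fixed $2^{-k}$-bumps. The $(k,n)$ term has $L^p$ norm $O(Mn^{-2}2^{k(D/p-\delta)})$, which is summable. The second claim follows by dominated convergence.
\end{proof}

The next lemma is the source of uniqueness. It needs no moments, because the H\"older bound tells us where to truncate.

\begin{lem}[Zero--one law]\label{lem:zeroone}
Assume (D). A local random distribution $b$ on $\R^d$ which lies a.s.\ in $\cC^\gamma$ for some $\gamma>-\theta$ is deterministic.
\end{lem}

\begin{proof}
Fix a test function $\psi$ and $\delta>0$, and let $(\zeta_y)$ be the partition of unity at scale $\mu\le 1$. There are a constant $L$ and an event of probability at least $1-\delta$ on which $|b(\psi\zeta_y)|\le L\mu^{\gamma+D}$ for all $\mu$ and $y$.

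Let $Y_y$ be the projection of $b(\psi\zeta_y)$ onto $[-L\mu^{\gamma+D},L\mu^{\gamma+D}]$. On the above event, $b(\psi)=\sum_yY_y$. By locality and (D), this sum has standard deviation $O(\mu^{\gamma+\theta})$, which tends to $0$ with $\mu$. If $b'$ is an independent copy of $b$, it follows that $\P(|b(\psi)-b'(\psi)|>t)\le2\delta$ for every $t>0$. Since $\delta$ is arbitrary, $b(\psi)$ is a.s.\ constant. Countably many test functions determine $b$.
\end{proof}

\begin{thm}[Classification of local models]\label{thm:main}
Assume Condition~\ref{cond:noise}, and suppose that $|\tau|>-\theta$ for every composite $\tau\in\sT$.
\begin{itemize}
\item[(a)] For each deterministic family
\[
c=(c_{\tau,\bn})\in\prod_{(\tau,\bn)\in\sT_-}\cC^{|\tau|+|\bn|},
\]
there is a model $T^c$ above $\xi$ given recursively on composite trees by
\begin{equation}\label{eq:Tc}
T^c_\tau=\sum_{j\ge0}(S_j-\E S_j)+\sum_{j\ge0}\cE_j(\E S_j)+\cD_{c_\tau},
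\end{equation}
with $S_j$ as in Lemma~\ref{lem:offdiag}. It is local for the natural family of $\xi$, and its seminorms have all moments.
\item[(b)] Every local model above $\xi$ is a.s.\ equal to $T^c$ for exactly one $c$.
\end{itemize}
\end{thm}

\begin{proof}
(a) We show by induction on the number of edges that $T^c_\tau$ exists, is local for the natural family, and satisfies
\begin{equation}\label{eq:B}
|\E T_\tau(\phi)|\lesssim\lambda^{|\tau|+D},\qquad\|T_\tau(\phi)-\E T_\tau(\phi)\|_p\lesssim\lambda^{|\tau|+D+\kappa}
\end{equation}
for all $\lambda$-bumps and all $p<\infty$. For single vertices this is (M), and for planted trees it follows from (L3). Let $\tau$ be composite and $\mu=2^{-j}$.

By \eqref{eq:Sj}, $S_j$ is local. For a $\mu$-bump $\phi$, use (F2) to write $S_j(\phi)$ as a series of products of two variables satisfying \eqref{eq:B}. In such a product, every term other than the product of the means gains a factor $\mu^\kappa$. H\"older's inequality gives
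\begin{equation}\label{eq:onescale}
|\E S_j(\phi)|\lesssim\mu^{|\tau|+D},\qquad\|S_j(\phi)-\E S_j(\phi)\|_p\lesssim\mu^{|\tau|+D+\kappa}.
\end{equation}
By the first bound and Lemmas~\ref{lem:diag} and~\ref{lem:extension}, the last two terms in \eqref{eq:Tc} are deterministic elements of $\cC_V^{|\tau|}$.

Now let $\phi$ be a $\lambda$-bump. If $\mu\ge4\lambda$ then $S_j(\phi)=0$. Otherwise write $S_j(\phi)=\sum_yS_j(\zeta_y\phi)$, using (F1) at scale $\mu$ in the root variable. The $y$-th summand is $\cF_{B(y,C\mu)}$-measurable and obeys \eqref{eq:onescale}. Hence (D) gives
\begin{equation}\label{eq:key}
\|S_j(\phi)-\E S_j(\phi)\|_p\lesssim(\lambda/\mu)^{D-\theta}\mu^{|\tau|+D+\kappa}=\lambda^{|\tau|+D+\kappa}(\mu/\lambda)^{|\tau|+\theta+\kappa}.
\end{equation}
Since $|\tau|+\theta>0$, this is $O(\lambda^{|\tau|+D+\kappa/2}2^{-j\kappa/2})$. By Lemma~\ref{lem:kolmogorov}, the first series in \eqref{eq:Tc} converges in $\cC_V^{|\tau|}$, a.s.\ and in every $L^p$. Summing \eqref{eq:key} over $j$ gives \eqref{eq:B}.

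Off the diagonal, \eqref{eq:Tc} equals $\sum_jS_j=T^\circ_\tau$, so (L2) holds. Every term is local and invariant under automorphisms of $\tau$. This completes the induction.

(b) Let $T$ be a local model. Suppose that $c$ has been found on the trees with fewer edges than $\tau$, so that $T=T^c$ on those trees. If $\tau$ is not composite, then $T_\tau=T^c_\tau$ by (L1) or (L3). Otherwise let $T'_\tau$ be given by \eqref{eq:Tc} with $c_\tau=0$.

By (L2), $T_\tau-T'_\tau$ is supported on the diagonal. By Lemma~\ref{lem:diag}, it equals $\cD_b$ for random $b_\bn\in\cC^{|\tau|+|\bn|}$, and
\[
b_\bn(\psi)=(T_\tau-T'_\tau)(\psi Q_\bn\Theta_j)\qquad\text{for every }j .
\]
If $\psi$ is supported in $U$, then $\psi Q_\bn\Theta_j$ is supported in $U^V$ for large $j$. So $b_\bn$ is local. As $|\tau|+|\bn|>-\theta$, it is deterministic by Lemma~\ref{lem:zeroone}. It depends only on the isomorphism class of $(\tau,\bn)$. Thus $T_\tau=T^c_\tau$ for $c_\tau=b$, and for no other choice.
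\end{proof}

We call a model \emph{stationary} if the law of its lift is invariant under simultaneous translation of all the variables.

\begin{cor}[Stationarity]\label{cor:stat}
In Theorem~\ref{thm:main}, let $\xi$ be stationary. Then $T^c$ is stationary if and only if all $c_{\tau,\bn}$ are constants, and in that case
\begin{equation}\label{eq:means}
\E T^c_\tau(\psi Q_\bn)=c_{\tau,\bn}\int\psi,\qquad(\tau,\bn)\in\sT_- .
\end{equation}
Thus, for any prescribed values of these finitely many means, there is exactly one stationary local model.
\end{cor}

\begin{proof}
Suppose that $c$ is constant on the trees smaller than $\tau$. On those trees, \eqref{eq:Tc} commutes with translations of $\xi$. So $\E S_j$ is translation invariant, and $\E S_j(\psi Q_\bn)=m_{j,\bn}\int\psi$ for constants $m_j=(m_{j,\bn})_{\bn\in N_\tau}$. Consequently
\begin{equation}\label{eq:statE}
\cE_j(\E S_j)=\E S_j-\cD_{m_j},
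\end{equation}
which annihilates $\psi Q_\bn$ for $\bn\in N_\tau$. Hence $\E T^c_\tau(\psi Q_\bn)=c_{\tau,\bn}(\psi)$. If $T^c$ is stationary, this forces $c_\tau$ to be constant. Conversely, if $c_\tau$ is constant, then $T^c_\tau$ commutes with translations of $\xi$. Both claims follow by induction.
\end{proof}

\begin{cor}[Independence suffices]\label{cor:indep}
Suppose that every composite tree has degree above $-D/2$. Let $T$ be a random model whose noise $\xi$ satisfies (M). Let $\cF_U$ be generated by all $T_\tau(\phi)$ with $\phi$ supported in $U^V$, and assume that $\cF_U$ and $\cF_{U'}$ are independent for sets at positive distance. Then $T=T^c$ for a deterministic $c$. In particular, $T$ is a measurable function of $\xi$.
\end{cor}

\begin{proof}
Apply Lemma~\ref{lem:examples}(a) and Theorem~\ref{thm:main}(b) to this family.
\end{proof}

The independence hypothesis passes to limits in law of models whose range of dependence tends to $0$. For such approximation schemes, tightness and convergence of the noise therefore identify every limit point up to a deterministic renormalisation.

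\begin{rem}
The degree condition in Corollary~\ref{cor:indep} cannot be dropped. Let $\xi=0$, and let $\sT$ consist of the subtrees of a composite $\tau$ with $|\tau|<-D/2$. One may then add $\cD_b$ to $T_\tau$, where $b_0$ is a white noise and the other $b_\bn$ vanish. This is the type of limit produced by variance renormalisation \cite{Hai25}.
\end{rem}

\subsection{Renormalised approximations}

We now identify the stationary local models with the familiar ones. For a smooth noise $\xi$ and constants $\ell=(\ell_{\tau,\bn})\in\R^{\sT_-}$, define the \emph{renormalised canonical model} by
\begin{equation}\label{eq:renorm}
T^{\xi,\ell}_\tau=\sum_{E'\subset E}\ \prod_{e\in E'}K_e\ \prod_\sigma C_\sigma .
\end{equation}
Here $\sigma$ runs over the components of $(V,E\setminus E')$. We set $C_\sigma=\xi_{\fl(v)}(x_v)$ if $\sigma$ is a single vertex $v$, $C_\sigma=\cD_{\ell_\sigma}$ if $\sigma$ is composite, and $C_\sigma=0$ if $\sigma$ is planted.

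In the coordinates $x_\rho,(z_e)_{e\in E}$, the distribution $\cD_{\ell_\sigma}$ is a combination of derivatives of a Dirac mass in the variables $(z_e)_{e\in\sigma}$. The coefficient $\ell_{\sigma,\bn}$ multiplies derivatives of degree $|\bn|$. Each term of \eqref{eq:renorm} is thus a tensor product times a smooth function, so it is well defined. Properties (L1)--(L3) are immediate, and the scaling bound follows from the first step of the next proof.

If we test \eqref{eq:renorm} against $\varphi\,\bx^\bn$ and apply the Leibniz rule, we obtain the extraction--contraction formula $(\ell\otimes\bPi)\Delta^-$ of \cite{BHZ19}, where $\bPi$ is the canonical model.\footnote{In \cite{BHZ19} noises are edges, so an extracted subtree may omit the noise at one of its vertices. Under our hypotheses, unplanted subtrees of this kind have positive degree and are not renormalised. Indeed, Lemma~\ref{lem:zeroone} forces $\alpha_i\le-\theta$ for every non-deterministic $\xi_i$.} For centred noise, the BPHZ constants are those for which the means \eqref{eq:means} vanish.

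\begin{thm}\label{thm:approx}
In Theorem~\ref{thm:main}, let $\xi$ be stationary and $c$ constant. Let $\xi^\eps$, $\eps\in(0,1]$, be smooth stationary noises such that $\xi^\eps(\psi)\to\xi(\psi)$ in probability for every test function $\psi$. Assume that, uniformly in $\eps$, they satisfy (M), they satisfy (D) for their natural families and $\mu\ge\eps$, and
\[
\|\partial^k\xi_i^\eps(0)\|_p\lesssim_{k,p}\eps^{\alpha_i+\kappa-|k|}.
\]
Then there is a unique $\ell^\eps$ such that $T^\eps=T^{\xi^\eps,\ell^\eps}$ satisfies \eqref{eq:means}, and the seminorms of $T^\eps-T^c$ tend to $0$ in every $L^p$. If $\xi^\eps\to\xi$ only in law, then $T^\eps\to T^c$ in law.
\end{thm}

\begin{proof}
The term $E'=\emptyset$ contributes $\ell_{\tau,\bn}\int\psi$ to \eqref{eq:means}, and the other terms involve only smaller trees. This determines $\ell^\eps$. We prove three statements by induction on the number of edges: \eqref{eq:B} holds for $T^\eps_\tau$ uniformly in $\eps$; $|\ell^\eps_{\tau,\bn}|\lesssim\eps^{|\tau|+|\bn|}$; and $T^\eps_\tau(\phi)\to T^c_\tau(\phi)$ in every $L^p$. Only composite $\tau$ need an argument. Choose $J$ with $\eps\le2^{-J}<2\eps$.

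\emph{Small scales.} Let $\phi$ be a $\lambda$-bump with $\lambda\lesssim\eps$, and consider a term of \eqref{eq:renorm} with $E'\ne\emptyset$ in the coordinates $x_\rho,(z_e)$. The integral over $x_\rho$ gives $\lambda^D$, and each kernel gives $\lambda^{\beta_e}$. A derivative of degree $|\bn|$ falling on $\phi$ or on the noises costs $O(\lambda^{-|\bn|})$. So each counterterm gives $\eps^{|\sigma|+|\bn|}\lambda^{-|\bn|}\lesssim\lambda^{|\sigma|}$, and each remaining noise gives $\eps^{\alpha_i+\kappa}\lesssim\lambda^{\alpha_i+\kappa}$. A term with no remaining noise is deterministic. Hence these terms satisfy \eqref{eq:B} for $\lambda\lesssim\eps$.

\emph{Counterterms.} Define $S^\eps_j$ for $j<J$ as in Lemma~\ref{lem:offdiag}, and put $S_J^\eps=\Theta_JT^\eps_\tau$. Then $T^\eps_\tau=\sum_{j\le J}S_j^\eps$. Define $m_j^\eps$ as in the proof of Corollary~\ref{cor:stat}, so that \eqref{eq:means} reads $\sum_{j\le J}m_j^\eps=c_\tau$.

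For $j<J$, the bounds \eqref{eq:onescale} hold by induction and give $|m^\eps_{j,\bn}|\lesssim2^{-j(|\tau|+|\bn|)}$. The previous step gives $m^\eps_{J,\bn}=\ell^\eps_{\tau,\bn}+O(\eps^{|\tau|+|\bn|})$. Since $|\tau|+|\bn|<0$, the bound on $\ell^\eps_{\tau,\bn}$ follows. Therefore the term $E'=\emptyset$ also satisfies \eqref{eq:B} for $\lambda\lesssim\eps$, and \eqref{eq:onescale} holds for $j=J$.

\emph{Large scales.} By \eqref{eq:statE},
\[
T^\eps_\tau=\sum_{j\le J}(S^\eps_j-\E S^\eps_j)+\sum_{j\le J}\cE_j(\E S^\eps_j)+\cD_{c_\tau}.
\]
For $\lambda\ge\eps$, the bounds \eqref{eq:ext1}, \eqref{eq:ext2} and \eqref{eq:key} apply to these terms uniformly in $\eps$. This proves \eqref{eq:B}. For a fixed $\phi$, it also shows that the terms decay geometrically in $j$, uniformly in $\eps$. For each fixed $j$, we have $S^\eps_j(\phi)\to S_j(\phi)$ in $L^p$ by \eqref{eq:Sj}, (F2) and the induction hypothesis. Comparing with \eqref{eq:Tc} completes the induction.

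To obtain convergence of the seminorms, repeat the argument with each $\alpha_i$, $i\geq1$, increased slightly and $\kappa$ decreased by the same amount. This changes neither $\sT_-$ nor the models, and Lemma~\ref{lem:kolmogorov} then applies to every tree containing a noise. On the other trees, $T^\eps=T^c$ by Lemma~\ref{lem:diag}, since composite trees without noise have positive degree.

For convergence in law, note that (M) gives tightness of $\xi^\eps$ in a local Sobolev space of negative order. Our hypotheses concern only the laws of the noises, so Skorokhod's representation theorem reduces the claim to the case just treated.
\end{proof}

\begin{cor}\label{cor:renorm}
In Theorem~\ref{thm:main}, let $\xi$ be stationary and let $\xi^\eps$ be its convolution with a compactly supported mollifier at scale $\eps$. A random model above $\xi$ is stationary and local if and only if it is the limit in probability of $T^{\xi^\eps,\ell^\eps}$ for some constants $\ell^\eps$. If $\xi$ is centred, then $T^0$ is the BPHZ model.
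\end{cor}

\begin{proof}
The mollified noises satisfy the hypotheses of Theorem~\ref{thm:approx}. Together with Theorem~\ref{thm:main} and Corollary~\ref{cor:stat}, this gives necessity and the last claim. Conversely, let $\phi$ be supported in $U^V$. By \eqref{eq:renorm}, $T_\tau^{\xi^\eps,\ell^\eps}(\phi)$ is $\cF_U$-measurable for small $\eps$. So any limit in probability is local, and it is also stationary.
\end{proof}

\subsection{Beyond variance blow-up}

Let $\xi$ be a fractional noise with its natural family, and suppose that $H_i\le1/2$ for at least one coordinate, which we take to be the first. Assume that each kernel has an exact order $\bar\beta_a$, in the sense that
\[
\lambda^{\bar\beta_a}\hat K_a(\lambda\cdot\omega)\to G_a(\omega)\qquad\text{as }\lambda\to\infty,
\]
locally uniformly in $\omega\ne0$. This holds for the truncated heat kernel, its spatial derivatives, and the truncated Heaviside function. The \emph{exact degree} $\deg\tau$ is defined like $|\tau|$, with $\bar\alpha$ for each noise and $\bar\beta_e$ for each edge.

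A \emph{star} is a composite tree in which every non-root vertex is a child of the root and has a non-zero label. Let $W$ be the set of its vertices with non-zero label, so that $n=|W|\ge2$. We call the star \emph{non-degenerate} if
\[
G_\tau(\omega)=\sum_\pi\prod_{e\in E}G_e(\omega_{\pi(e_+)}),\qquad\omega\in(\R^d\setminus\{0\})^W,
\]
is not identically zero on $\{\sum_v\omega_v=0\}$. Here $\pi$ runs over the label-preserving permutations of $W$. In Example~\ref{ex:rp}, the star $\Xi_i\cI(\Xi_j)$ is non-degenerate exactly when $i\ne j$.

\begin{thm}[Non-existence]\label{thm:nonexist}
If $\sT$ contains a non-degenerate star $\tau$ with $\deg\tau\le-D/2$, then there is no local model above $\xi$. More strongly, no family of local random distributions indexed by the subtrees of $\tau$ satisfies (L1)--(L3), even if no scaling bounds are required.
\end{thm}

\begin{proof}
Suppose that such a family exists. It is a measurable function of $\xi$. The Cameron--Martin norm of a component is given, up to a constant factor, by $\|h\|_*^2=\int|\hat h|^2/w$. It is finite on $C_c^\infty$, since $1/w$ is locally integrable and tempered. So $\Delta_hF(\xi)=F(\xi+h)-F(\xi)$ is defined a.s.\ for every measurable $F$ and every $h\in C_c^\infty(\R^d,\R^m)$. We denote the components of $h$ by $h^i$.

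\emph{Step 1: mixed differences.} Let $\sigma$ be a subtree of $\tau$ that contains the root and has $n_\sigma\ge1$ noises. Let $h_1,\dots,h_k$ have disjoint supports, where $k\ge n_\sigma$. We claim that a.s.
\begin{equation}\label{eq:diff}
\Delta_{h_1}\cdots\Delta_{h_k}T_\sigma=\prod_{e\in\sigma}K_e\ \sum_{\pi}\prod_{v\in W\cap\sigma}h_{\pi(v)}^{\fl(v)}(x_v),
\end{equation}
where $\pi$ runs over the bijections $W\cap\sigma\to\{1,\dots,k\}$. The sum is empty if $k>n_\sigma$.

If $n_\sigma=1$, then $T_\sigma$ is linear in $\xi$ by (L1) or (L3), and \eqref{eq:diff} holds. Let $n_\sigma\ge2$. On $\{z_e\ne0\}$ we have $T_\sigma=K_e(A\otimes\xi_i)$, where $A=T_{\sigma_e^-}$ and $i=\fl(e_+)$. Writing $\Delta_I=\prod_{l\in I}\Delta_{h_l}$ and $[k]=\{1,\dots,k\}$, we have
\[
\Delta_{[k]}(A\otimes\xi_i)=(\Delta_{[k]}A)\otimes\Big(\xi_i+\sum_lh^i_l\Big)+\sum_l(\Delta_{[k]\setminus\{l\}}A)\otimes h_l^i .
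\]
By induction, \eqref{eq:diff} holds off the diagonal. Next, every point of $\R^d$ has a neighbourhood $U$ on which $h_1$ or $h_2$ vanishes. When all variables lie in $U$, the left side of \eqref{eq:diff} is zero by locality, and the right side is zero too. This proves the claim.

Fix a real $\varphi\in C_c^\infty(\R^d)$ with $\varphi\neq0$, and let $F=T_\tau(\varphi(x_\rho))$. Given real test functions $(h_v)_{v\in W}$, regard $h_v$ as a shift of the component $\xi_{\fl(v)}$. Let $\Lambda((h_v)_v)$ be the integral of the right side of \eqref{eq:diff}, for $\sigma=\tau$, against $\varphi(x_\rho)$. This multilinear form is defined for arbitrary supports. In Fourier variables its kernel is a constant multiple of
\[
\hat\Lambda(\omega)=\hat\varphi\Big(-\sum_v\omega_v\Big)\sum_\pi\prod_e\hat K_e(\omega_{\pi(e_+)}),
\]
with $\pi$ as in the definition of $G_\tau$.

\emph{Step 2: $\Lambda$ is Hilbert--Schmidt.} Let $\psi_v$, $v\in W$, be smooth $1$-periodic functions on $\R$ with mean $1$ and disjoint supports. For $h\in C_c^\infty$, write $h^{v,N}(x)=h(x)\psi_v(Nx_1)$, where $x_1$ is the first coordinate of $x$.

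If $H_1=1/2$, then $\|he^{itx_1}\|_*=\|h\|_*$. If $H_1<1/2$, then $\|he^{itx_1}\|_*$ is bounded in $t$ and tends to $0$ as $|t|\to\infty$. Expanding $\psi_v$ in a Fourier series, we get $\limsup_N\|h^{v,N}\|_*\le C\|h\|_*$ with $C$ independent of $h$.

Let $f_1,\dots,f_M\in C_c^\infty$ be orthonormal for $\|\cdot\|_*$. By the last bound there is $\delta>0$, independent of $M$ and of the $f_j$, such that for large $N$ the map
\[
J_N\colon(a_{v,j})\mapsto\delta\sum_{v,j}a_{v,j}f_j^{v,N}
\]
has norm at most $1/2$ from $\R^{nM}$ to the Cameron--Martin space. We can therefore realise the noise as $\xi=\xi'+J_NZ$. Here $Z$ is a standard Gaussian vector, and $\xi'$ is an independent Gaussian field with covariance $1-J_NJ_N^*$ relative to that of $\xi$. The law of $\xi'$ is equivalent to that of $\xi$.

Let $Z'$ be an independent copy of $Z$, and put $h_v=\delta\sum_j(Z'_{v,j}-Z_{v,j})f_j^{v,N}$. These shifts have disjoint supports. Conditionally on $(Z,Z')$, the law of $\xi$ is equivalent to its unconditional law. So Step 1 gives a.s.
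\[
\Lambda((h_v)_v)=\sum_{I\subset W}(-1)^{n-|I|}F\Big(\xi+\sum_{v\in I}h_v\Big).
\]
Each argument of $F$ has the law of $\xi$. Hence $\P(|\Lambda((h_v)_v)|>2^nt)\le2^n\P(|F|>t)$ for all $t>0$.

The kernels are integrable, so the Riemann--Lebesgue lemma gives $\Lambda((f^{v,N}_{j_v})_v)\to\Lambda((f_{j_v})_v)$ as $N\to\infty$. The same tail bound therefore holds for
\[
Y=\delta^n\sum_{(j_v)}\Lambda((f_{j_v})_v)\prod_v(Z'_{v,j_v}-Z_{v,j_v}).
\]
Hypercontractivity gives $\E Y^4\le9^n(\E Y^2)^2$, so $\P(Y^2>\E Y^2/2)\ge9^{-n}/4$ by the Paley--Zygmund inequality, unless $Y=0$. Since $F$ is finite, we can fix $t$ with $2^n\P(|F|>t)<9^{-n}/4$. Then $\E Y^2\le2\cdot4^nt^2$. Thus $\sum_{(j_v)}\Lambda((f_{j_v})_v)^2$ is bounded uniformly over all finite orthonormal systems in $C_c^\infty$.

By the Riesz representation theorem, $\Lambda$ has a Fourier kernel in $L^2(\prod_vw(\omega_v)\dif\omega)$. Such a kernel is a tempered distribution by the Cauchy--Schwarz inequality, so it is the one found in Step 1. We conclude that
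\begin{equation}\label{eq:HS}
\int|\hat\Lambda(\omega)|^2\prod_{v\in W}w(\omega_v)\dif\omega<\infty .
\end{equation}

\emph{Step 3: divergence.} Let $\Sigma=\{u\in(\R^d)^W:\sum_vu_v=0,\ 1\le\max_v|u_v|<2\}$, and fix $v_0\in W$. For $j\ge0$, consider the points $\omega$ obtained from $2^j\cdot u$, $u\in\Sigma$, by adding an arbitrary $q\in\R^d$ to the coordinate $v_0$. These regions are disjoint for different $j$.

The density $w$ is homogeneous of degree $-2\bar\alpha-D$. So the $j$-th region contributes to \eqref{eq:HS} the amount
\[
2^{j((n-1)D-2\sum_e\bar\beta_e-n(2\bar\alpha+D))}I_j=2^{-j(2\deg\tau+D)}I_j ,
\]
where, by Fatou's lemma and non-degeneracy,
\[
\liminf_jI_j\ge\int|\hat\varphi(q)|^2\dif q\int_\Sigma|G_\tau(u)|^2\prod_vw(u_v)\dif u>0 .
\]
Since $2\deg\tau+D\le0$, the contributions have an infinite sum. This contradicts \eqref{eq:HS}.
\end{proof}

Combining Theorems~\ref{thm:main} and~\ref{thm:nonexist} with Lemma~\ref{lem:examples}(b), we obtain a dichotomy.

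\begin{cor}\label{cor:dichotomy}
Let all $H_i\le1/2$, and take the exponents $\alpha_i<\bar\alpha$ and $\beta_a\le\bar\beta_a$ sufficiently close to their exact values. Suppose that the smallest exact degree of a composite tree in $\sT$ is attained by a non-degenerate star $\tau$. Then a local model exists if and only if $\deg\tau>-D/2$. In that case the local models are exactly the $T^c$.
\end{cor}

\begin{expl}
In each of the following equations, subcriticality implies that no tree has exact degree below $\bar\alpha$. Replacing a branch by a noise therefore cannot raise the degree, and the minimum is attained by the star indicated. Let $G$ be the symbol of the heat kernel.
\begin{itemize}
\item For the KPZ equation with noise white in time and of index $H\le1/2$ in space, $D=3$ and $\bar\alpha=H-2$. The star $(\partial_x\cI\Xi)^2$ has degree $2H-2$ and $G_\tau=2|\omega_xG|^2$. A local model exists if and only if $H>1/4$, although the equation is subcritical for all $H>0$.
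\item For the multiplicative heat equation with the same noise, $\Xi\cI(\Xi)$ has degree $2H-2$ and $G_\tau=2\operatorname{Re}G$. The threshold is again $H=1/4$.
\item For the $\Phi^4$ equation in three space dimensions, $D=5$. The star $(\cI\Xi)^3$ has degree $3(\bar\alpha+2)$, and $G_\tau$ has no zeros. If all $H_i\le1/2$, a local model exists if and only if $\bar\alpha>-17/6$, whereas subcriticality requires only $\bar\alpha>-3$.
\end{itemize}
For $d=1$, the star $\Xi_1\cI(\Xi_2)$ has degree $2H-1$, and we recover the threshold $H=1/4$ of \cite{CF26,Han26}.
\end{expl}

\end{document}
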